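\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\T}{\mathbb T}
\newcommand{\G}{\mathcal G}\newcommand{\PP}{\mathcal P}\newcommand{\Sc}{\mathcal S}
\newcommand{\B}{\mathcal B}\newcommand{\E}{\mathcal E}\newcommand{\one}{\mathbf 1}
\newcommand{\bb}{\mathfrak b}
\DeclareMathOperator{\Fav}{Fav}\DeclareMathOperator{\Lip}{Lip}\DeclareMathOperator{\sinc}{sinc}
\newtheorem{theorem}{Theorem}\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\begin{document}

\title[Favard length of the Sierpinski gasket]{The $n$-th generation of the $1$-dimensional Sierpinski gasket has Favard length $\frac{9}{\pi n}(\log n+C_*+o(1))$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bond and Volberg bounded the Favard length of the $n$-th generation of the $1$-dimensional Sierpinski gasket by $Cn^{-c}$, and Bateman and Volberg bounded it from below by $c\log n/n$. We find the first two terms of its asymptotic expansion. They come from a description of the individual projections: in almost every direction the projected length obeys Kolmogorov's law for the survival probability of a critical branching process, and near the three tiling directions it follows a birth and death process. The results extend to every gasket generated by three homotheties of ratio $1/3$.
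\end{abstract}
\maketitle

\section{Definitions and result}

For $v\in\C$ put $v_\theta=\operatorname{Re}(ve^{-i\theta})$. The \textbf{Favard length} of $E\subset\C$ is
$$\Fav(E)=\frac1\pi\int_0^\pi|\{v_\theta:v\in E\}|\,d\theta .$$
Let $e_j=e^{i\pi(1/2+2j/3)}$. For a word $w\in\{-1,0,1\}^n$ let $z(w)=\sum_{k\le n}3^{-k}e_{w_k}$. As in \cite{BV1}, $\G_n$ is the union of the discs of radius $3^{-n}$ centered at the points $z(w)$. We take them closed.

Write $E_n$ for the projection of $\G_n$ in direction $\theta$, and $u_n(\theta)=|E_n|$. Let $f_n(x)$ be the number of discs whose projections contain $x$. The function $u_n$ decreases with $n$, and is even and $\pi/3$-periodic in $\theta$. Define the \textbf{variance} of the direction $\theta$ by
$$\sigma^2(\theta)=\lim_{n\to\infty}\frac1{4n}\int_\R f_n^2\,dx .$$

\begin{theorem}\label{main}
For almost every $\theta$ this limit exists and is positive and finite. Moreover
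$$\Fav(\G_n)=\frac9{\pi n}\big(\log n+C_*+o(1)\big),\qquad
C_*=\log\frac{\pi}{6\sqrt3}+\int_0^{\pi/6}\Big(\frac4{3\sigma^2(\theta)}-\frac1\theta\Big)d\theta,$$
and the integral converges absolutely.
\end{theorem}

\begin{theorem}\label{profile}
For almost every $\theta$ we have $n\,u_n(\theta)\to2/\sigma^2(\theta)$. Also
$$\int_0^{\pi/6}|u_n-p_n|\,d\theta=o(1/n),\qquad\text{where }\ p_n(\theta)=\frac{2}{4/\sqrt3+n\sigma^2(\theta)} .$$
\end{theorem}

The first explicit upper bounds for such sets are due to Peres and Solomyak \cite{PS}. Nazarov, Peres and Volberg \cite{NPV} proved a power law for the four-corner Cantor set, and Bond and Volberg \cite{BV1,BV2} proved one for the gasket. Other digit sets are treated in \cite{BV3,BLV,M}. The lower bound $\Fav(\G_n)\ge c\log n/n$ is in \cite{BaV}. The strongest related upper bound we know of is $C(\log n)^A/n$, obtained by Marshall and Uriarte-Tuero \cite{MU} for the four-corner set. For random Cantor sets, Chang, Shmerkin and Suomala \cite{CSS} found sharp decay rates, in some cases with a limiting constant, and made the connection with branching processes explicit. That connection guides our proof.

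\section{General philosophy}\label{phil}

Choose $x$ at random and regard $f_n(x)$ as the size of the $n$-th generation of a population. Its mean is constant. If different discs reproduced independently, Kolmogorov's estimate for critical branching processes \cite{AN} would give $u_n\sim2/(n\sigma^2)$. They do not, but discs with a remote common ancestor turn out to be almost uncorrelated, and this will be enough. At $\theta=0$ the projected triangles tile an interval and $\sigma^2$ vanishes linearly, which produces the logarithm. The variance also vanishes at other tiling directions, and we must show that these contribute only to $C_*$.

Below, $N$ is large, $0<\theta\le\pi/6$, $\kappa=10^{-7}$ and $\delta=10^{-9}$. Constants $C,c$ are absolute. Section \ref{pairs} constructs a set $\E_N$ with $|\E_N|\le CN^{-100}$, outside which $\sigma^2$ exists and is finite. The proof has three parts.

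\begin{theorem}\label{apriori}
There are $\beta>0$ and $B_0$ with the following property. For each $B=3^b\in[B_0,N^2]$ there is a set $\mathcal R_{N,B}\supset\E_N$ of measure at most $C(\log N)^3/B$ such that
$$u_n(\theta)\le CB^{1-\beta}\,\frac{\log N}{n}\qquad(\theta\ge B^{-1/2},\ \theta\notin\mathcal R_{N,B},\ \sqrt N\le n\le N).$$
\end{theorem}

\begin{theorem}\label{near}
The function $\sigma^{-2}-3/(4\theta)$ is integrable on $(0,\pi/6]$. We have $\sigma^2=\frac43\theta(1+o(1))$ uniformly on $(0,N^{-\delta}]\setminus\E_N$. For fixed $A>1$, $u_N-p_N\to0$ uniformly on $[\frac1{AN},\frac AN]\setminus\E_N$.
\end{theorem}

\begin{theorem}\label{kolm}
Put $K=N\sigma^2(\theta)$. There are a constant $A_0$ and sets $\Gamma_N\subset[N^{-\delta},\pi/6]$ with $|\Gamma_N|\le N^{-4\delta}$ such that
$$u_N(\theta)=\frac2K\big(1+O(K^{-\kappa})\big)$$
in both of the following cases:
\begin{itemize}
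\item[(a)] $\theta\in[A_0/N,N^{-\delta}]\setminus\E_N$;
\item[(b)] $\theta\in[N^{-\delta},\pi/6]\setminus\Gamma_N$. In this case $K\ge\sqrt N$.
\end{itemize}
\end{theorem}

\begin{proof}[Deduction of Theorems \ref{main} and \ref{profile}]
Apply Borel--Cantelli to the sets $\Gamma_N$ along $N=j^{1/\delta}$. Since $u_n$ is monotone, $nu_n\to2/\sigma^2$ almost everywhere.

Next we bound $N\int|u_N-p_N|$. Both functions are at most $2$, so $\E_N$ is negligible and $(0,\frac1{AN})$ contributes $O(1/A)$. The interval $[\frac1{AN},\frac AN]$ contributes $o(1)$. By case (a), $[\frac AN,N^{-\delta}]$ contributes $O(A^{-\kappa})$. By case (b), $[N^{-\delta},\pi/6]\setminus\Gamma_N$ contributes $O(N^{-\kappa/2}\log N)$. On $\Gamma_N$ we have
$$N\int_{\Gamma_N}p_N\le2\int_{\Gamma_N}\Big|\sigma^{-2}-\frac3{4\theta}\Big|+2N^\delta|\Gamma_N|\to0 .$$
For $u_N$, sort $\theta\in\Gamma_N$ by the least $B=3^b\in[N^{3\delta},N^2]$ with $\theta\notin\mathcal R_{N,B}$. Theorem \ref{apriori} gives
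$$N\int_{\Gamma_N}u_N\le C(\log N)^4\Big(N^{3\delta}|\Gamma_N|+\sum_BB^{-\beta}+N^{-1}\Big)\to0 .$$
Letting $N\to\infty$ and then $A\to\infty$ proves Theorem \ref{profile}.

Let $p_N^0$ be $p_N$ with $\frac43\theta$ in place of $\sigma^2$. Then
$$\int_0^{\pi/6}p_N^0\,d\theta=\frac3{2N}\log\Big(1+\frac{\pi N}{6\sqrt3}\Big).$$
Also $N(p_N-p_N^0)$ tends to $2(\sigma^{-2}-\frac3{4\theta})$ and is dominated by the modulus of this limit. Since $\Fav(\G_N)=\frac6\pi\int_0^{\pi/6}u_N$, Theorem \ref{main} follows.
\end{proof}

\section{Counting pairs}\label{pairs}

We write $\|\cdot\|$ for the norm of $L^2(\R)$, and put $\hat g(\xi)=\int g e^{-ix\xi}dx$, $\check g(x)=g(-x)$, $g\star h=\check g*h$ and $g_{[s]}(x)=3^sg(3^sx)$. For a word $w$ of length $|w|=k$ let
$$x_w=z(w)_\theta,\qquad g_w(x)=g(3^k(x-x_w)),\qquad T^kg=\sum_{|w|=k}g_w .$$
The operator $T$ preserves integrals, and $f_k=T^k\one_{[-1,1]}$. Let $\mu$ be the projection of the natural probability measure on the gasket. It lives on $[-\frac12,\frac12]$, and $T^k(\mu*g)=\mu*g_{[k]}$. The letter $R\ge2$ denotes an absolute constant, fixed in Section \ref{zeros} independently of what precedes it.

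Let $\Lambda$ be the lattice generated by the differences $e_i-e_j$. These seven vectors, which we call digits, are distinct modulo $3\Lambda$. For $|w|=|w'|=k$ the vector $v=3^k(z(w)-z(w'))$ thus has a unique expansion $\sum_{j<k}3^j\epsilon_j$ in digits. It arises from $3^k\gamma(v)$ pairs, where $\gamma(v)=3^{-\#\{j:\epsilon_j\ne0\}}$.

Let $D_j$ be the set of those $v$ whose last nonzero digit is $\epsilon_j$, and let $D_{<k}=\{0\}\cup\bigcup_{j<k}D_j$. On $D_j$ we have $|v|\asymp3^j$, and $\gamma(D_j)=2\cdot3^j$. Put
$$\PP_j(\Psi)=\sum_{v\in D_j}\gamma(v)\Psi(v_\theta),\qquad
\Sc^k\Psi(x)=\sum_{v\in D_{<k}}\gamma(v)\Psi(3^kx+v_\theta).$$
The operator $\Sc$ preserves integrals, $\PP_j\Sc^k=\PP_{j+k}$, and $T^kg\star T^kh=\Sc^k(g\star h)$. In particular,
\begin{equation}\label{pair}
\langle T^kg,T^kh\rangle=\langle g,h\rangle+\sum_{j<k}\PP_j(g\star h).
\end{equation}
Let $\Pi_k=1+\sum_{j<k}\PP_j(\one_{[-2R,2R]})$. Then $\int_0^\pi\Pi_k\,d\theta\le C(k+1)$. For $g$ supported in $[-R,R]$ we have $\|T^kg\|^2\le\Pi_k\|g\|^2$.

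\begin{lemma}\label{decor}
Let $c_0=1/240$. There are decreasing sets $\B_m$ with $|\B_m|\le C3^{-c_0m}$ such that, for $\theta\notin\B_m$, we have $\Pi_k\le3^{2c_0m}$ for $k\le3^{c_0m}$, and
$$\sum_{j\le3^{c_0m}}\PP_j(|\Sc^m\Psi|)\le C3^{-c_0m}\Lip\Psi$$
for every Lipschitz $\Psi$ supported in $[-2R,2R]$ with $\int\Psi=0$.
\end{lemma}

\begin{proof}
The bound on $\Pi_k$ is Markov's inequality. We may assume $m$ is large. Let $l=\lfloor m/10\rfloor$ and $\mathsf k(y)=\frac12\operatorname{sgn}(y)e^{-|y|}$. If $\Theta$ is the compactly supported primitive of $\Psi$, then $\Psi=\mathsf k*(\Psi'-\Theta)$. Hence $|\Sc^l\Psi|\le C(\Lip\Psi)\,\Xi_\theta$, where
$$\Xi_\theta(x)=\one_{[-2R,2R]}(x)\int_{-2R}^{2R}|\Sc^l\mathsf k(x-3^{-l}y)|\,dy .$$
It follows that $\PP_j(|\Sc^m\Psi|)\le C(\Lip\Psi)\,\PP_{j+m-l}(\Xi_\theta)$.

By Plancherel's theorem and polar coordinates,
$$\int_0^\pi\|\Xi_\theta\|_1^2\,d\theta\le C3^{-l}\int_{\R^2}\Big|\sum_{v\in D_{<l}}\gamma(v)e^{iv\cdot\zeta}\Big|^2\frac{|\zeta|\,d\zeta}{(1+|\zeta|^2)^2}.$$
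The sum is periodic, with mean square $\sum\gamma(v)^2=(5/3)^l$. So the right side is at most $C(5/9)^l\le C3^{-l/2}$. As $\mathsf k$ has bounded variation, $\Xi_\theta(x)$ is $C9^l$-Lipschitz in $\theta$.

Cut $[0,\pi)$ into intervals $J$ of length about $3^{-3l}$. Call $J$ good if $\|\Xi_\theta\|_1\le3^{-l/8}$ for some $\theta\in J$. The other intervals have total length at most $C3^{-l/4}$. For good $J$ we have $\|\sup_{\theta\in J}\Xi_\theta\|_1\le C3^{-l/8}$.

If $v\in D_i$ with $i\ge m-l$, the set $\{\theta:|v_\theta|\le2R\}$ meets $O(1)$ intervals $J$, and $|\partial_\theta v_\theta|\ge|v|/2$ on it. The integral of $\Xi_\theta(v_\theta)$ over the good intervals is therefore at most $C3^{-l/8}/|v|$. That of $\PP_i(\Xi_\theta)$ is at most $C3^{-l/8}\le C3^{-3c_0m}$. Sum over $j$ and use Markov's inequality. Finally, replace the $m$-th exceptional set by the union of those with index at least $m$.
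\end{proof}

Let $\theta\notin\B_m$ and $j\ge m$. If $\int\Psi=0$, the lemma bounds $\PP_j(\Psi)=\PP_0(\Sc^j\Psi)$ by $C3^{-c_0j}\Lip\Psi$. Applying this to $\Sc\Psi_0-\Psi_0$, where $\Psi_0$ is a fixed bump of integral $1$, shows that $\PP_j(\Psi_0)$ converges geometrically. Thus, for every Lipschitz $\Psi$ supported in $[-2R,2R]$,
\begin{equation}\label{equi}
\PP_j(\Psi)=\sigma^2\int\Psi+O(3^{-c_0j}\Lip\Psi).
\end{equation}
By \eqref{pair} with $g=h=\one_{[-1,1]}$, this $\sigma^2$ is the limit defined in Section 1.

From now on
$$M=M(N)=\lceil100c_0^{-1}\log_3N\rceil,\qquad M'=2000M,\qquad\E_N=\B_M,$$
and $\theta\notin\E_N$. A \emph{test function} is a real function supported in $[-R,R]$ with Lipschitz constant at most $N^3$.

\begin{lemma}\label{weight}
Let $g,h$ be test functions with $\int g=0$. Let $M\le k\le N$, $0\le W\le1$ and $\Lip W\le3^{k-2M}$. Then
$$\int W\,T^kg\,T^kh=\langle T^kg,T^kh\rangle\int W\,d\mu+O(N^{-90}).$$
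\end{lemma}

\begin{proof}
Expand the left side as $\sum_{w,w'}\int W\,(T^Mg)_w(T^Mh)_{w'}$ over words of length $k-M$. Replacing $W$ by $W(x_w)$ costs at most $C3^{-M}\Pi_kN^6$. The terms with $w\ne w'$ then have total modulus at most $\sum_{j<k}\PP_j(|\Sc^M(g\star h)|)\le CN^{-94}$. The diagonal terms give $\langle T^Mg,T^Mh\rangle(\int W\,d\mu+O(3^{-M}))$. The case $W=1$ lets us replace $T^M$ by $T^k$ here.
\end{proof}

\begin{lemma}\label{trim}
Let $g$ be a test function with $\int g=0$. Let $\mathcal U$ be a set of words of length $j\le3M$, and $g''=\sum_{w\in\mathcal U}g_w$. For all $k\ge0$,
$$\|T^kg''\|^2\le3^{-j}\#\mathcal U\,\|g\|^2+\sum_{i<M'}\PP_i(|g\star g|)+N^{-90}.$$
\end{lemma}

\begin{proof}
If $k\le M'-j$, expand the square over words of length $k+j$ and take absolute values. For larger $k$, \eqref{pair} adds the terms $\PP_i(g''\star g'')$ with $i\ge M'-j$. Since $\int g''=0$ and $\Lip(g''\star g'')\le3^{7M}$, their sum is $O(3^{-M})$ by \eqref{equi}.
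\end{proof}

We also need a smooth version of $f_k$. Define $\chi$ by $\hat\chi(\xi)=\prod_{j\ge1}\sinc(3^{-j}\xi)$, where $\sinc y=(\sin y)/y$. This is a smooth even probability density, positive exactly on $(-\frac12,\frac12)$. Put
$$F_s=\mu*\chi_{[s]},\qquad V(s)=\|F_s\|^2,\qquad Y_s=\mu*(\chi')_{[s]} .$$
Then $F_k\le Cf_k$, so $V(k)\le C\Pi_k$ and $u_kV(k)\ge1$. Conversely,
\begin{equation}\label{fF}
\#\{w:|w|=k,\ |x_w-x|\le3^{1-k}\}\le CF_{k-2}(x).
\end{equation}
By \eqref{pair} and \eqref{equi}, $V(k+1)-V(k)=\sigma^2+O(3^{-c_0k})$ for $k\ge M$.

This increment is also $\frac1{2\pi}\int|\hat\mu(\xi)|^2\mathsf m(3^{-k}\xi)\,d\xi$, where
$$\mathsf m(\xi)=(1-\sinc^2(\xi/3))\,\hat\chi(\xi/3)^2 .$$
We have $0\le\mathsf m(\xi)\le(\xi/3)^2\hat\chi(\xi/3)^2$, and $\mathsf m(\xi)\ge c\xi^2$ on $[-3,3]$. So if $\psi\in C_c^\infty$ has integral zero, then $|\hat\psi(3^{-t}\xi)|^2\le C_\psi\sum_{i\ge0}3^{-i}\mathsf m(3^{-i}\xi)$ for $0\le t\le1$. Consequently, when $\sigma^2\ge1/N$,
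\begin{equation}\label{LP}
\|Y_k\|^2\ge\sigma^2/2\quad(k>M),\qquad\|\mu*\psi_{[s]}\|^2\le C_\psi\sigma^2\quad(s\ge M).
\end{equation}

\section{Stacks}

We stop at the first generation in which a large stack appears, as in \cite{NPV,MU}. Given $K\ge1$, call a triadic interval $I$ \emph{heavy} if $\mu(I)>K|I|$. Let $\Omega_k$ be the complement of the union of the heavy intervals of length at least $3^{-k}$. For $r\ge1$ let $\Omega_k^r$ be the set of points at distance more than $r3^{-k}$ from $\R\setminus\Omega_k$.

The triadic intervals of length $3^{-k}$ in $\Omega_k$ have mass at most $K3^{-k}$. This has two consequences. First,
\begin{equation}\label{count}
\#\{w:|w|=k,\ x_w\in\Omega^1_k,\ |x_w-x|\le r3^{-k}\}\le CrK\qquad(x\in\R).
\end{equation}
Second, each maximal heavy $I$ with $|I|\ge3^{-k}$ accounts for at most $CrK3^{-k}\le Cr\mu(I)3^{-k}/|I|$ of the mass of $\Omega_k\setminus\Omega_k^r$. Therefore
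\begin{equation}\label{layer}
\sum_{k\ge0}\mu(\Omega_k\setminus\Omega_k^r)\le Cr .
\end{equation}

The next lemma is a form of the combinatorial argument of \cite{NPV}.

\begin{lemma}\label{prop}
Let $\alpha>0$ and $\tau\ge1$. Suppose $\mu(\Omega_n)\le1-\alpha$ whenever $K\ge1$ and $\max(\tau K,N^{1/3})\le n\le N$. Then $u_n\le C_\alpha\tau/n$ for $\sqrt N\le n\le N$, provided $N$ is large in terms of $\alpha$.
\end{lemma}

\begin{proof}
For such $K$ and $n$, at least $\alpha3^n$ discs of generation $n$ project into the $\frac323^{-n}$-neighborhood of $\R\setminus\Omega_n$. That neighborhood has length at most $4/K$. Hence $u_{n+n'}\le4/K+(1-\alpha)u_{n'}$ for all $n'$. Taking $K=C_\alpha2^i$ and repeating this $C_\alpha$ times improves the bound $2^{1-i}$ to $2^{-i}$. So $u_n\le2^{-i}$ as soon as $C_\alpha(\tau2^i+(i+1)N^{1/3})\le n\le N$.
\end{proof}

\begin{lemma}\label{CZ}
Let $\psi\in C_c^\infty$ have integral zero, and let $b\ge0$. Let $G_k$ be finitely many functions with $|G_k|\le A$ such that $G_k*\psi_{[k+b]}$ vanishes outside $\Omega_k$. Then
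$$\Big|\sum_k\int G_k*\psi_{[k+b]}\,d\mu\Big|\le C_\psi\Big(K\sum_k\|G_k\|^2\Big)^{1/2}+C_\psi(b+1)A .$$
\end{lemma}

\begin{proof}
Take the Calder\'on--Zygmund decomposition of $\mu$ along the maximal heavy intervals. The good part is a probability density bounded by $3K$. It gives the first term, because $\sum_k|\hat\psi(3^{-k}\xi)|^2\le C_\psi$. The bad part on an interval $I$ of length $3^{-j}$ has mean zero. It contributes nothing for $k\ge j$, and at most $C_\psi A\mu(I)\min(1,3^{k+b-j})$ for $k<j$. Sum over $k$ and $I$.
\end{proof}

\begin{lemma}\label{bounded}
Let $\sigma^2\ge1/N$ and $H=\max_{j\le4M}\|f_j\|_\infty$. Then $u_n\le CH/(n\sigma^2)$ for $\sqrt N\le n\le N$.
\end{lemma}

\begin{proof}
Suppose $N^{1/3}\le n\le N$ and $\mu(\Omega_n)>1/2$. For $2M\le k\le n$ take a weight $W_k$ as in Lemma \ref{weight} that equals $1$ on $\Omega^6_{k-2M}$ and vanishes outside $\Omega^5_{k-2M}$. By that lemma, \eqref{LP} and \eqref{layer},
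$$\Sigma:=\sum_k\int W_kY_k^2\ge cn\sigma^2 .$$
On $\Omega_{k-2M}^2$ we have $f_j\le Hf_{k-2M}\le CHK$ for $k-2M\le j\le k$. Thus $|W_kY_k|\le CHK$. Also, no point within $3^{-k}$ of the support of $W_k$ lies in a triadic interval of length at least $3^{-k}$ that is heavy for the threshold $CHK$.

Apply Lemma \ref{CZ} with that threshold, with $G_k=W_kY_k$, $b=0$ and $\psi=-\chi'$. It gives $\Sigma\le C(HK\Sigma)^{1/2}+CHK$, so $n\le CHK/\sigma^2$. Since $\sigma^2\le V(M+1)+1\le CH$, Lemma \ref{prop} applies with $\tau=CH/\sigma^2$.
\end{proof}

\section{Avoiding the zeros of the Riesz product}\label{zeros}

Here we prove Theorem \ref{apriori}. With $\omega=e^{i\theta}$ and $\varphi(\zeta)=\frac13\sum_je^{-ie_j\cdot\zeta}$ we have $\hat\mu(\xi)=\prod_{j\ge1}\varphi(3^{-j}\xi\omega)$. As in \cite{BLV}, we work with frequencies at which this product is not too small. We show that, at a positive proportion of the relevant frequencies $|\xi|\le B$, it exceeds $1/B$ by a power of $B$.

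\subsection*{Mahler measure}
The function $|\varphi|$ is defined on the torus $\T$ dual to $\Lambda$. Let $d(\zeta)$ be the distance to $0$ in $\T$. For primitive $v\in\Lambda$, the line orthogonal to $v$ projects to a circle $\T_v\subset\T$. The mean of $\log|3\varphi|$ over $\T_v$ is the logarithmic Mahler measure of a polynomial $1+x^p+x^q$ with $0\le p\le q$, $q>0$. It is nonnegative. This polynomial is reciprocal only if $q=2p$, that is, only if $v$ is parallel to some $e_j$. We call such $v$ \emph{special}.

Smyth's theorem \cite{Sm} says that if $P\in\mathbb Z[x]$, $P(0)\ne0$ and $x^{\deg P}P(1/x)\ne\pm P(x)$, then $P$ has Mahler measure at least $1.32$. The mean of $\log|3\varphi|$ over $\T$ is $\frac1{2\pi}\int_0^{2\pi}\log^+|1+e^{ix}|\,dx>0$. So we can fix $\beta>0$ such that the means over $\T$ and over all nonspecial circles are at least $12\beta\log3$.

\subsection*{Choice of multipliers}
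Let $v_*=3e_0\in\Lambda$. Fix $J$ with $4/(2J+1)\le\beta/4$, and put
$$Q_0(\zeta)=\frac1{2J+1}\sum_{|j|\le J}e^{ijv_*\cdot\zeta}.$$
The classes of $\pm v_*$ are the two classes of $\Lambda/3\Lambda$ that contain no digit. So no nonzero multiple of $v_*$ belongs to any $D_j$. Fix a real $\psi\in C_c^\infty$ with $\int\psi=0$, $\|\psi\|=1$ and $\|\psi'\|^2\le\beta/4$. Let $\epsilon>0$ be a small constant. In particular, $Q_0\ge\frac12$ and $|\varphi|\ge\frac12$ where $d<\epsilon$.

The zeros of $\varphi$ are nondegenerate and satisfy $3\zeta=0$ in $\T$. Hence $d(3\zeta)\le C_1|\varphi(\zeta)|$, which is the observation behind \cite[\S3]{BV1}. Put $\epsilon'=\epsilon/C_1$ and $\ell(\zeta)=\log^+(\epsilon/d(\zeta))$. Treating $d(\zeta)<\epsilon$ and $d(\zeta)\ge\epsilon$ separately, we find
\begin{equation}\label{cob}
\log^+\frac{\epsilon'}{|\varphi(\zeta)|}\le\ell(3\zeta)-\ell(\zeta)+\one_{d(\zeta)<\epsilon}\log3\qquad(d(3\zeta)>0).
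\end{equation}
Choose a real polynomial $P$ with $e^{-\epsilon}\le P(t^2)\max(t,\epsilon')\le1$ on $[0,1]$, and let $r=\varphi P(|\varphi|^2)$. Then $|r|\le1$ and $\varphi\bar r\ge0$. With $U=-\log\max(|\varphi|,\epsilon')$, choose a real even trigonometric polynomial $Q$ on $\T$ such that
$$U+\epsilon+3\cdot\one_{d<\epsilon}\le Q^2\le U+2\epsilon+3\cdot\one_{d<2\epsilon}.$$
By \eqref{cob},
\begin{equation}\label{cob2}
-\log(\varphi\bar r)(\zeta)\le Q(\zeta)^2+2\ell(3\zeta)-2\ell(\zeta).
\end{equation}
The set $\{d<2\epsilon\}$ has measure $O(\epsilon)$ in $\T$ and in every $\T_v$. Fix $\epsilon$ so that the mean of $Q^2/\log3$ is at most $1+\beta/4$ on special circles, and at most $1-12\beta+\beta/4$ on $\T$ and on the other circles.

For $B=3^b$ define a real measure $a$ and a function $S$ by
$$\hat a(\xi)=\hat\mu(\xi/B)\prod_{j=1}^br(3^{-j}\xi\omega),\qquad
S(\xi)=\frac{\sum_{j=1}^bQ(3^{-j}\xi\omega)^2}{b\log3}+4Q_0(\xi\omega)^2+\frac{\xi^2}{B^2}.$$
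Then $|\hat a|\le1$ and $\hat\mu\,\overline{\hat a}\ge0$. If $S(\xi)\le1-\beta$, then $\ell(\xi\omega)=0$ and $|\hat\mu(\xi/B)|\ge\cos\frac12$. Summing \eqref{cob2} over $\zeta=3^{-j}\xi\omega$, the terms in $\ell$ telescope, and we get
\begin{equation}\label{large}
\hat\mu(\xi)\overline{\hat a(\xi)}\ge cB^{\beta-1}\qquad\text{whenever }S(\xi)\le1-\beta .
\end{equation}

Let $g(x)=\psi(Bx)$. The $b+2$ squares in $S$ define real functions $g_0,\dots,g_{b+1}$ of integral zero, the last being $g'/B$, with
$$\sum_j|\hat g_j|^2=S|\hat g|^2,\qquad\sum_j\|g_j\|_1\|g_j\|_\infty\le C/B .$$
The supports of $\psi$, $g_j$, $a*g$ and $a*g*\check g$ are bounded uniformly in $b$ and $\theta$. Fix $R$ so that they lie in $[-R/2,R/2]$.

\subsection*{The exceptional directions}
Let $\mathcal N\subset\Lambda$ consist of $0$ and the frequencies of $Q^2$ and $Q_0^2$. Let $\mathcal Y=\{3^{-j}y:y\in\mathcal N,\ 0\le j\le b\}$. Define $\mathcal R_{N,B}$ as the union of $\E_N$ and the set of $\theta$ at which the following inequality fails:
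\begin{equation}\label{adm}
\sum_{v\in D_{<M'}\setminus\{0\}}\gamma(v)\,\#\{y\in\mathcal Y\setminus\{v\}:|(v-y)_\theta|\le R/B\}\le1/b .
\end{equation}
Here $|v-y|\ge c|v|$, so the left side has integral at most $CbM'/B$. Thus $|\mathcal R_{N,B}|\le C(\log N)^3/B$.

Now let $\theta\ge B^{-1/2}$ and $\theta\notin\mathcal R_{N,B}$. We claim that, for $b$ large and $k\ge M'$,
\begin{equation}\label{full}
B\|T^kg\|^2=1+O(1/b),\qquad B\sum_j\|T^kg_j\|^2\le1-5\beta .
\end{equation}
Use \eqref{pair}. The terms $\PP_i$ with $i\ge M'$ are negligible by \eqref{equi}, and \eqref{adm} with $y=0$ gives the first estimate.

For the second, let $\Psi=\psi\star\psi$. The function $B\sum g_j\star g_j$ equals $-\Psi''(Bx)$ plus a combination, with bounded coefficients, of the bumps $\Psi(B(x-y_\theta))$, $y\in\mathcal Y$. By \eqref{adm}, the terms with $v\ne0$ and $y\ne v$ contribute $O(1/b)$. So do those with $y=v\ne0$: the polynomial $Q_0^2$ produces none, and $Q^2(3^{-j}\,\cdot)$ produces them only for $O(1)$ values of $j$.

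It remains to treat $v=0$. The derivative term gives $\|\psi'\|^2\le\beta/4$. The $Q_0$ term gives $4/(2J+1)\le\beta/4$, since $(v_*)_\theta=3\sin\theta>R/B$. If $Q^2=\sum c_ye^{iy\cdot\zeta}$, the remaining term is $\sum c_y\tau_y/\log3$, where
$$\tau_y=\frac1b\sum_{i<b}\Psi(3^iy_\theta)=\min\Big(1,\frac1b\log_3^+\frac1{|y_\theta|}\Big)+O(1/b).$$
Among the primitive vectors parallel to nonzero elements of $\mathcal N$, let $y^0$ minimize $|y^0_\theta|$. For $y\in\mathcal N\setminus\mathbb Zy^0$ we have $\tau_y=O(1/b)$. For the nonzero multiples of $y^0$ in $\mathcal N$ we have $\tau_y=\tau+O(1/b)$, with a single $\tau\in[0,1]$. So, up to $O(1/b)$, the sum $\sum c_y\tau_y$ is a convex combination of the means of $Q^2$ over $\T$ and $\T_{y^0}$, with weights $1-\tau$ and $\tau$.

If $y^0$ is special, then $|y^0_\theta|\ge c\theta\ge cB^{-1/2}$ and $\tau\le\frac12+O(1/b)$. In all cases the remaining term is at most $1-6\beta+\beta/4+O(1/b)$. This proves \eqref{full}.

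\subsection*{Removing the stacks}
Let $A$ be a large constant, and let
$$\max(AKB^{1-\beta}\log N,\ N^{1/3})\le n\le N .$$
By Lemma \ref{prop}, it suffices to derive a contradiction from $\mu(\Omega_n)>1-\beta$. For $n/2\le k\le n$ put $k'=k-2M$ and
$$\eta_k=\mu(\Omega_{k'}\setminus\Omega_k^{5R})+\mu(\Omega_{k'}\setminus\Omega_{k'}^{5R}).$$
By \eqref{layer}, $\sum\eta_k\le CM$. So at least $n/4$ values of $k$ satisfy $K\eta_k\le C/A$. We consider only these.

Let $T_*^kh$ be the sum of $h_w$ over the words of length $k$ with $x_w\in\Omega_k^{R+1}$. Suppose $h$ is supported in $[-R,R]$. Then $T^k_*h$ vanishes outside $\Omega_k$, and $|T^k_*h|\le CK\|h\|_\infty$ by \eqref{count}. It equals $T^kh$ on $\Omega_k^{2R+1}$, and its $L^1$ norm off that set is at most $\eta_k\|h\|_1$. Hence
$$\|T_*^kh\|^2\le\|T^kh\|^2+CK\eta_k\|h\|_1\|h\|_\infty ,$$
and \eqref{full} gives
\begin{equation}\label{up}
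B\|T_*^kg\|^2\le2,\qquad B\sum_j\|T_*^kg_j\|^2\le1-4\beta .
\end{equation}

We need a lower bound as well. Take a weight $W$ as in Lemma \ref{weight}, equal to $1$ on $\Omega_{k'}^{5R}$ and to $0$ outside $\Omega_{k'}^{4R}$. Then
$$B\int W(T^kg)^2\ge1-\beta-\eta_k-C/b .$$
We must discard the part of this integral over $X=\Omega_{k'}^{4R}\setminus\Omega_k^{2R+1}$.

Write $T^{2M}g=g^\flat+g''$, where $g''$ collects the $g_w$ whose supports meet that of another $g_{w'}$. By \eqref{adm} these words form a proportion at most $1/b$. Lemma \ref{trim} and \eqref{adm} then give $B\|T^{k'}g''\|^2\le3/b$. Since $|g^\flat|\le C$, we have $|T^{k'}g^\flat|\le CK$ on $X$. Also $\int_X|T^{k'}g^\flat|\le\int_XT^k|g|\le\eta_k\|g\|_1$. Thus $B\int_X(T^kg)^2\le C/A+C/b$, and for $A$ and $b$ large,
\begin{equation}\label{down}
B\|T_*^kg\|^2\ge1-2\beta .
\end{equation}

By Plancherel's theorem there is a positive measure $\varrho$, depending on $k$, with $\langle T_*^kh_1,T_*^kh_2\rangle=\int\hat h_1\overline{\hat h_2}\,d\varrho$. Consider the measure $B|\hat g|^2\varrho$. By \eqref{up} it gives $\{S>1-\beta\}$ mass at most $1-3\beta$. By \eqref{down} it therefore gives $\{S\le1-\beta\}$ mass at least $\beta$.

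Put $h=B\,a*g*\check g$ and $G_k=T_*^k(a*g)$, so that $T_*^kh=G_k*\check\psi_{[k+b]}$. Since $\|a*g\|_\infty\le\|\hat g\|_1\le C$, we have $|G_k|+|T_*^kh|\le CK$. Also $\|G_k\|^2\le2/B$.

Split $\mu$ into its $3^k$ pieces. Those omitted from $T_*^k$ contribute at most $CK\eta_k$ in modulus to $\int T_*^kh\,d\mu$. The others contribute $B\int\hat\mu\,\overline{\hat a}\,|\hat g|^2d\varrho$, which is at least $cB^{\beta-1}$ by \eqref{large}. Summing over $k$ and using Lemma \ref{CZ}, we obtain
$$cnB^{\beta-1}\le C(Kn/B)^{1/2}+C(b+M)K .$$
Thus $n\le CKB^{1-\beta}\log N$, which is false for $A$ large. Theorem \ref{apriori} is proved.\qed

\section{Births and deaths near the tiling direction}\label{bd}

We prove Theorem \ref{near}. At $\theta=0$ the numbers $3^jx_w$, $|w|=j$, are distinct points of $\frac{\sqrt3}2\mathbb Z$. So $\|f_j\|_\infty\le C$ whenever $3^j\theta\le1$. Since $\|f_{i+j}\|_\infty\le\|f_i\|_\infty\|f_j\|_\infty$, for small $\theta$ we have
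\begin{equation}\label{sup}
\|f_j\|_\infty\le C_D\qquad(j\le D\log(1/\theta)).
\end{equation}

Let $I=[\alpha_-,\alpha_+]$ be the convex hull of the support of $\mu$. Its length is $L=\frac{\sqrt3}2\cos\theta$. Put $h=\frac32\sin\theta$. Consecutive projections of the $e_j$ differ by $L+h$ and $L-h$. Hence
$$T\one_I=\one_I+\one_{J_+}-\one_{J_-},$$
where $J_+$ is an overlap and $J_-$ is a gap, both of length $h/3$. Let $\nu_k=T^k\one_I$, which counts triangles, and let $\bb=\one_{J_+}+\one_{J_-}$. Then $|\nu_{k+1}-\nu_k|\le T^k\bb$. For $U$ supported in $I$,
\begin{equation}\label{P0}
\PP_0(U\star U)=\frac23\int_0^hU(\alpha_-+y)\,U(\alpha_+-h+y)\,dy .
\end{equation}

Within $0.1$ of an endpoint of $I$, the function $\bb$ vanishes and only one summand of $TU$ is present. Induction on $j$ gives
\begin{equation}\label{ends}
\int_{\operatorname{dist}(x,\partial I)\le y}T^j\bb\,dx\le10\,y\int\bb\le Cy\theta\qquad(j\ge0,\ y>0).
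\end{equation}

\subsection*{The variance}
Let $k(\theta)=M(\theta^{-1/\delta})$. Fix a small $\theta_0$, and let $\mathcal X$ be the set of $\theta$ with $\theta>\theta_0$ or $\theta\in\B_{k(\theta)}$. For $t\le\theta_0$ we have $\mathcal X\cap(0,t]\subset\B_{k(t)}$. This set has measure $O(t^{100})$, and equals $\E_N$ when $t=N^{-\delta}$.

For $\theta\notin\mathcal X$ and $k=k(\theta)$, estimates \eqref{sup}--\eqref{ends} give
$$\PP_k(\one_I\star\one_I)=\PP_0(\nu_k\star\nu_k)=\tfrac23h+O(k\theta^2).$$
By \eqref{equi}, it follows that
$$\sigma^2=\tfrac43\theta+O(\theta^2\log(1/\theta))\qquad(\theta\notin\mathcal X).$$

As $\int_{\mathcal X}d\theta/\theta<\infty$, it remains to integrate $\sigma^{-2}$ over $\mathcal X$. Apply Theorem \ref{apriori} with $N=B^3$. If $\theta\ge B^{-1/2}$, $\theta\notin\mathcal R_{N,B}$ and $\Pi_M\le B$, then
$$cB^{2+\beta}/\log B\le1/u_N\le V(N)\le CB+B^3\sigma^2 .$$
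So $\sigma^{-2}\le CB^{1-\beta}\log B$ on $\mathcal X$ outside a set of measure $C(\log B)^3/B$. Summing over $B=3^b$ gives $\int_{\mathcal X}\sigma^{-2}<\infty$.

\subsection*{The range $\theta\asymp1/N$}
Let $\theta\in[\frac1{AN},\frac AN]\setminus\E_N$. In the rest of this section, constants may depend on $A$. We have $\|\nu_k\|^2\le CV(k)\le C$ for $k\le N$. For $M\le k\le N$ put $U_k=\sum_{j=k-M}^kT^j\bb$. We claim that
\begin{equation}\label{single}
\int U_k(U_k-1)\le CM^3\theta^2 .
\end{equation}

The function $U_k$ arises from $0$ by $M+1$ steps $U\mapsto\bb+TU$, followed by steps $U\mapsto TU$. Each step raises $\int U(U-1)$ by at most $\PP_0(U\star U)+2\int\bb\,TU$. Both terms involve only the values of $U$ within $h$ of $\partial I$. In the first $M'$ steps, $U\le CM$ by \eqref{sup}, so the increase is at most $CM^2\theta^2$ by \eqref{ends}. The later steps add terms $\PP_j(U_M\star U_M)$ with $j\ge M'-M-1$. Since $\Lip(U_M\star U_M)\le3^{2M}$, these sum to at most $CN\sigma^2M^2\theta^2+3^{-M}$ by \eqref{equi}. This proves \eqref{single}.

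Fix $z_*\in(0,1)$, and for $z\in[z_*,1]$ let $\Phi_k(z)=\int(1-z^{\nu_k})$. Where $U_k=T^k\bb=1$, we have $\nu_k=\nu_{k-M}$ and $\nu_{k+1}=\nu_k\pm1$. By \eqref{single},
$$\Phi_{k+1}(z)-\Phi_k(z)=-\sum_\pm(z^{\pm1}-1)\int z^{\nu_{k-M}}\,T^k\one_{J_\pm}+o(\theta).$$

The function $\nu_{k-M}$ has at most $2\cdot3^{k-M}$ jumps. The intervals $x_w+3^{-k}I$ containing a jump lie in a set of measure $C3^{-M}$. By Cauchy--Schwarz they form a proportion $O(3^{-M/2})$ of all these intervals. So we may replace $T^k\one_{J_\pm}$ by $\frac h{3L}\nu_k$. We may then replace $z^{\nu_{k-M}}$ by $z^{\nu_k}$, since the two differ on a set of measure $O(M\theta)$. Thus, uniformly in $k$ and $z$,
$$\Phi_{k+1}(z)-\Phi_k(z)=\frac h{3L}(1-z)^2\Phi_k'(z)+o(\theta).$$

For $n\in\{N-M,N\}$ define $z_k$ by $(1-z_k)^{-1}=(1-z_*)^{-1}+(n-k)h/(3L)$. As $|\Phi_k''|\le\|\nu_k\|^2\le C$, we get $\Phi_{k+1}(z_{k+1})=\Phi_k(z_k)+o(\theta)$. Therefore
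$$\Phi_n(z_*)=\Phi_M(z_M)+o(1)=L(1-z_M)+o(1).$$
Now $\Phi_n(z_*)\le|\{\nu_n\ge1\}|\le\Phi_n(z_*)/(1-z_*)$. Letting $z_*\to0$ gives
$$|\{\nu_n\ge1\}|=\Big(\frac1L+\frac{Nh}{3L^2}\Big)^{-1}+o(1)=p_N+o(1).$$
Finally, $E_N$ contains $\{\nu_N\ge1\}$ and lies within $3^{-N}$ of $\{\nu_{N-M}\ge1\}$. The latter set has at most $3^{N-M}$ components. Hence $u_N=p_N+o(1)$, and Theorem \ref{near} is proved.\qed

\section{Kolmogorov's estimate}

Let $\tilde Y_s=-(\log3)\,\mu*(x\chi)_{[s]}$. Then $\partial_sF_s=-3^{-s}\partial_x\tilde Y_s$ and $\partial_xF_s=3^sY_s$. Integration by parts gives
\begin{equation}\label{ito}
V'(s)=2\int Y_s\tilde Y_s,\qquad\partial_s\Phi(s,\lambda)=-\lambda^2\int e^{-\lambda F_s}Y_s\tilde Y_s,
\end{equation}
where now $\Phi(s,\lambda)=\int(1-e^{-\lambda F_s})\,dx$.

\begin{lemma}\label{feller}
Let $\theta\notin\E_N$, and let $K=N\sigma^2$ exceed a large absolute constant. Assume:
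\begin{itemize}
\item[(i)] $V(M)+M^4\sigma^2\le K^\kappa$.
\item[(ii)] $u_n\le K^\kappa/(n\sigma^2)$ for $\sqrt N\le n\le N$.
\item[(iii)] For $3M\le t<3M+1$, each of $Y_t$, $\tilde Y_t$, $F_t-F_0$ is a sum $q'+q''$. Here $q'$ is supported in $[-1,1]$, $|q'|\le K^{0.005}$, $\Lip q'\le3^{7M}$, and $\|T^kq''\|\le\sigma K^{-4\kappa}$ for all $k$.
\end{itemize}
Then $u_N=\frac2K(1+O(K^{-\kappa}))$.
\end{lemma}

\begin{proof}
By (i), $K\le N^{1.01}$. By (i) and \eqref{LP}, $|V'(s)|\le C\sigma^2$ and $V(s)=s\sigma^2+O(K^\kappa)$ for $s\ge M$. The main step is the estimate
\begin{equation}\label{pde}
\Big|\int e^{-\lambda F_s}Y_s\tilde Y_s-\frac12V'(s)\int F_se^{-\lambda F_s}\Big|\le C\sigma^2K^{-8\kappa}
\end{equation}
for $NK^{-0.1}\le s\le N$ and $0<\lambda\le2K^{3\kappa-1}$.

Let $k=\lfloor s\rfloor-3M$, $t=s-k$ and $\Delta=F_s-F_k$. The operator $T^k$ sends the three functions in (iii) to $Y_s$, $\tilde Y_s$ and $\Delta$. Summing over these three functions, put $Z_j=\sum|T^jq'|$ and $Z''=\sum|T^kq''|$. Then
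$$|Y_s|+|\tilde Y_s|+|\Delta|\le Z_k+Z'',\qquad Z_j\le3K^{0.005}f_j .$$
Since $\partial_sF_s=(\log3)\,\mu*((x\chi)')_{[s]}$, \eqref{LP} gives $\|\Delta\|+\|Z_j\|\le CM\sigma$ for $j\ge M$.

\emph{A small bad set.} Let $\ell=\lfloor NK^{-0.2}\rfloor$ and $p=\lceil5\ell/c_0\rceil$. Let $X$ be the union of the sets
$$\{T^{k-\ell}\one_{E_\ell}>K^{0.3}\},\qquad\{f_k>K^{1.05}\},\qquad\{(f_{\ell+p})_w>K^{0.95}\}\quad(|w|=k-\ell-p).$$
By (ii) and \eqref{fF},
$$|X|\le u_\ell K^{-0.3}+\|f_k\|^2K^{-2.1}+\|f_{\ell+p}\|^2K^{-1.9}\le CK^{\kappa-1.1}.$$
The set $X$ has at most $C3^k$ components, so its $2\cdot3^{-k-M}$-neighborhood obeys the same bound. By Cauchy--Schwarz, the integral of $F_s$ over that neighborhood is at most $K^{-0.04}$. Hence so is the $\mu$-measure of the $3^{-k-M}$-neighborhood. Lemma \ref{weight} gives
\begin{equation}\label{bad}
\int_X(Y_s^2+\tilde Y_s^2)\le C\sigma^2K^{-0.04},\qquad\int_XF_s\le K^{-0.04}.
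\end{equation}

\emph{Large jumps.} We show that, off $X$, a large jump requires two distantly related families to jump together. Let $G=(Z_\ell-K^{0.6})_+$. Then $\int G\le CM^2\sigma^2K^{-0.6}$ and $\Lip(G\star G)\le81^\ell$. Off $X$ we have
$$Z_k\le K^{0.9}+\sum_{|w|=k-\ell-p}(T^pG)_w ,$$
and each summand is at most $3K^{0.955}$. If in addition $Z_k>K^{0.96}$, it follows that $Z_k^2\le8\sum_{w\ne w'}(T^pG)_w(T^pG)_{w'}$. Integrating and using \eqref{equi} and (i),
\begin{equation}\label{jump}
\int_{\{Z_k>K^{0.96}\}\setminus X}Z_k^2\le8\sum_{p\le j<k-\ell}\PP_j(G\star G)\le8K\Big(\int G\Big)^2+C3^{-\ell}\le\sigma^2K^{-0.1}.
\end{equation}

\emph{Freezing the exponential.} Since $f_k\le K^{1.05}$ off $X$, the restriction of $e^{-\lambda F_k}$ to $\R\setminus X$ is $N^23^k$-Lipschitz. Extend it to $W:\R\to[0,1]$ with the same constant. By Lemma \ref{weight},
$$\int WY_s\tilde Y_s=\frac12V'(s)\int WF_s+O(N^{-90}).$$
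Off $X$ we have $|e^{-\lambda F_s}-W|\le\min(1,\lambda|\Delta|)$. Where $|\Delta|\le2K^{0.96}$ this is at most $K^{-0.03}$. Where $|\Delta|>2K^{0.96}$ we have
$$|Y_s\tilde Y_s|\le4Z_k^2\one_{Z_k>K^{0.96}}+4(Z'')^2 .$$
So \eqref{bad}, \eqref{jump} and (iii) yield $\int|e^{-\lambda F_s}-W||Y_s\tilde Y_s|\le C\sigma^2K^{-8\kappa}$. Also
$$\int|e^{-\lambda F_s}-W|F_s\le K^{-0.04}+\lambda\|\Delta\|\,\|F_s\|\le CK^{-0.04}.$$
This proves \eqref{pde}.

\emph{Characteristics.} Let $N/2\le n\le N$ and $s_0=NK^{-0.1}$. For $s_0\le s\le n$ define
$$1/\lambda(s)=K^{1-3\kappa}+\tfrac12(V(n)-V(s)).$$
By \eqref{ito} and \eqref{pde}, the derivative of $\Phi(s,\lambda(s))$ is $O(\sigma^2K^{-2-2\kappa})$. At $s_0$ we use $\Phi(s_0,\lambda)=\lambda+O(\lambda^2V(s_0))$. Hence
$$\Phi(n,K^{3\kappa-1})=\frac2{n\sigma^2}\big(1+O(K^{-\kappa})\big).$$
Since $F_N$ is supported in $E_N$, the lower bound for $u_N$ follows.

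For the upper bound let $n'=\lfloor NK^{-\kappa}\rfloor$ and $n=N-n'$. The set $E_N$ is a union of copies $x_w+3^{-n}E_{n'}$, and $u_{n'}\le2K^{2\kappa-1}$ by (ii). Count the copies meeting each triadic interval of length $3^{-n}$ by \eqref{fF}. This gives
$$u_N\le\int\min(1,CK^{2\kappa-1}F_{n-2})\le(1-e^{-cK^\kappa})^{-1}\,\Phi(n-2,K^{3\kappa-1}),$$
as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{kolm}]
In case (a), $\sigma^2\asymp\theta$ by Theorem \ref{near}, and $\|f_j\|_\infty\le C$ for $j\le4M$ by \eqref{sup}. If $A_0$ is large, this gives (i), and (iii) with $q''=0$. Lemma \ref{bounded} gives (ii).

For case (b), take $B=3^b\in[N^{5\delta},3N^{5\delta})$ and $m=\lfloor10^{-3}\log_3N\rfloor$. Let $\Gamma_N$ be the part of $[N^{-\delta},\pi/6]$ covered by $\mathcal R_{N,B}$, $\B_m$ and $\{\Pi_{4M}>N^{5\delta}\}$. Then $|\Gamma_N|\le N^{-4\delta}$.

Outside $\Gamma_N$ we have $V(M+1)\le CN^{5\delta}$, and $u_n\le N^{5\delta}/n$ for $\sqrt N\le n\le N$ by Theorem \ref{apriori}. Since $1/u_N\le V(N)\le CN^{5\delta}+N\sigma^2$, we get $cN^{-5\delta}\le\sigma^2\le CN^{5\delta}$. As $\kappa=100\delta$, (i) and (ii) follow.

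To check (iii), consider $q=\mu*\psi_{[t]}$, where $0\le t<3M+1$ and $\psi$ is $\chi'$, $x\chi$ or $(x\chi)'$. If $t<m$, take $q''=0$. Otherwise write $q=T^jg$, where $j=\lfloor t\rfloor-m$, $g=T^mg_0$ and $g_0=\mu*\psi_{[t-\lfloor t\rfloor]}$. Let $\mathcal U$ consist of the words $w$ of length $j$ for which more than $3^m$ words $w'$ satisfy $|x_w-x_{w'}|\le2\cdot3^{-j}$. Put $q''=\sum_{w\in\mathcal U}g_w$.

In both cases $q'=q-q''$ satisfies $|q'|\le C9^m\le CN^{0.002}$ and $\Lip q'\le C9^t$. Also $3^{-j}\#\mathcal U\le3^{-m}\Pi_j$ and $\|g\|^2\le C\Pi_m$. Since $g\star g=\Sc^m(g_0\star g_0)$ and $\theta\notin\B_m$, Lemmas \ref{trim} and \ref{decor} give
$$\|T^kq''\|^2\le C3^{-m}N^{10\delta}+C3^{-c_0m}+N^{-90}\le N^{-40\kappa}.$$
This handles $Y_t$ and $\tilde Y_t$. For $F_t-F_0$, integrate the decompositions of $\partial_sF_s$ over $[0,t]$, which costs a factor $CM$. So (iii) holds, and Lemma \ref{feller} completes the proof.
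\end{proof}

\section{The general three-map case}

Let $\mathcal F$ be the attractor of three maps $z\mapsto z/3+b_j$ with noncollinear $b_j$. Suppose its convex hull is a triangle of area $\mathsf A$ with medians of lengths $m_1,m_2,m_3$. Let $\mathcal F_n$ be the $3^{-n}$-neighborhood of $\mathcal F$.

\begin{theorem}
There is a constant $C_{\mathcal F}$ such that
$$\Fav(\mathcal F_n)=\frac{12\mathsf A^2}{\pi}\Big(\frac1{m_1^3}+\frac1{m_2^3}+\frac1{m_3^3}\Big)\frac{\log n}n+\frac{C_{\mathcal F}}n+o(1/n).$$
\end{theorem}

\begin{proof}
After a translation, $\mathcal F$ is the image of our gasket under a linear map $\mathsf L$. For some $n_0$ we have $\mathsf L\G_{n+n_0}\subset\mathcal F_n\subset\mathsf L\G_{n-n_0}$. A bounded shift of $n$ does not affect the expansion, so it suffices to treat $\mathsf L\G_n$. A change of variables gives
$$\Fav(\mathsf L\G_n)=\frac1\pi\int_0^\pi u_n(\theta)\,\frac{|\det\mathsf L|^2}{|\mathsf L(ie^{i\theta})|^3}\,d\theta=\frac1\pi\int_0^{\pi/6}u_n(\theta)\,\mathsf w(\theta)\,d\theta,$$
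where the smooth weight $\mathsf w$ is obtained by summing over the symmetries of $u_n$. Our own triangle has area $3\sqrt3/16$ and medians $3/4$, so $\mathsf w(0)=8\mathsf A^2\sum m_j^{-3}$.

By Theorem \ref{profile} we may replace $u_n$ by $p_n$. The integral of $\mathsf w(0)p_n$ was computed in Section \ref{phil}. Finally, $n\int(\mathsf w-\mathsf w(0))p_n$ converges by dominated convergence, because $\theta/\sigma^2$ is integrable.
\end{proof}

We have no closed form for $C_*$, and we do not treat sets generated by four or more maps. Section \ref{zeros} uses the fact that $\varphi$ has only isolated zeros, all at points of order three.

\end{document}
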